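\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Lebesgue constants and Gaussian cubature]
{Lebesgue constants and Gaussian cubature on general domains in $d$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $K\subset\RR^d$ be any compact set that has an interior point and satisfies Markov's inequality. Every projection of $C(K)$ onto the polynomials of degree $n$, and in particular every Lagrange interpolation, is shown to have norm at least $c_d(\log n)^d$ for large $n$. This is Faber's theorem in $d$ variables with the sharp exponent: the order attained by the nodes of Li and Xu cannot be improved on any such domain. We also prove that the geometry behind their construction is necessary. The order $(\log n)^d$ can occur only if, at each interior point, the convex body of normalized gradients of bounded polynomials is a polytope. Under mild conditions on the weight, Gaussian cubature formulas of arbitrarily high degree can exist only if this body tiles $\RR^d$ with a lattice.
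\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In one variable, the best possible behavior of polynomial interpolation has been known for a century. The Lebesgue constant of the Chebyshev nodes is of order $\log n$, and Faber \cite{Fa} proved that no other nodes on an interval do better. By the theorem of Lozinski and Kharshiladze, the same lower bound holds for every projection onto the polynomials of degree $n$ (see \cite[Chapter 6]{Ch}). The proof moves to the circle and averages the projection over rotations, which turns it into the Fourier partial sum.

In several variables the domain becomes part of the problem. Let $\Pi_n^d$ be the space of polynomials of total degree at most $n$. For a compact set $K\subset \RR^d$ with nonempty interior, put
$$
 \lambda_n(K):=\inf\left\{\|P\|:\ P \text{ is a projection of } C(K) \text{ onto } \Pi_n^d\right\}.
$$
The Lebesgue constant of any set of interpolation nodes in $K$ is at least $\lambda_n(K)$. On the ball $\lambda_n(K)$ grows like a power of $n$ when $d\ge2$ \cite{Su}, whereas the Padua points on the square have Lebesgue constant $O((\log n)^2)$ \cite{Padua}. For every $d$, Li and Xu \cite{LX} used the tiling of $\RR^d$ by the fundamental domain of the lattice $A_d$ to obtain a region $\Delta^*$ with two remarkable properties. It carries interpolation nodes with Lebesgue constant $O((\log n)^d)$, and it carries a weight function that has Gaussian cubature formulas of all degrees.

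Two questions arise from this example. Can another domain, or another choice of nodes, give a smaller order than $(\log n)^d$? Are the polytope and the tiling only a convenient device, or must they be present whenever these two phenomena occur? We answer both questions for compact sets that satisfy Markov's inequality. This class contains the convex bodies, the closures of bounded Lipschitz domains and the compact subanalytic sets that are closures of their interiors \cite{PP}. Our main result, Theorem \ref{thm:faber}, gives
\begin{equation}\label{eq:main}
 \lambda_n(K)\ge c_d(\log n)^d, \qquad n\ge n_0(K),
\end{equation}
where $c_d>0$ depends only on the dimension. For the second question we attach to each interior point $x$ of $K$ the convex body
$$
 \Omega(x):=\lim_{n\to\infty}\left\{n^{-1}\nabla p(x):\ p\in\Pi_n^d \text{ real},\ \max\nolimits_K|p|\le1\right\}.
$$
If $\Omega(x)$ fails to be a polytope at a single point, then $\lambda_n(K)/(\log n)^d\to\infty$ (Theorem \ref{thm:polytope}). If a measure on $K$, subject to mild conditions, has Gaussian cubature formulas of infinitely many degrees, then $\Omega(x)$ tiles $\RR^d$ with a lattice (Theorem \ref{thm:gauss}). We prove only the necessity of these conditions, and we do not determine the best constant in \eqref{eq:main}.

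The earlier lower bounds of order $(\log n)^d$ that we know of depend on a group acting on the domain or on a cover of it. For Fourier partial sums over convex sets the bound is due to Yudin \cite{Yu}; see \cite{KL, Li} for further results, including Podkorytov's convex sets with intermediate growth. Szabados and V\'ertesi \cite{SV} extended the averaging argument to trigonometric polynomials of given total degree, and the cube is reached from there by the cosine substitution. A general domain has no such group.

Our substitute is a local one. The idea that polynomials on the scale $1/n$ resemble band-limited functions is well established; see \cite{BO} and, for interpolation in one variable, \cite{Tao}. For centrally symmetric convex bodies, Huang \cite{Hu} recently identified the limit as a Paley--Wiener space whose spectrum is the dual ball of the Baran metric (cf.\ \cite{BLMR}). He combined this with \cite{LM} to relate cubature to tiling, and Section 5 follows his line of argument. His polynomials are built from the explicit extremal function of such a body. No such formula is available for a general $K$, and a limit theorem alone would only show that $\lambda_n(K)$ is unbounded. To obtain \eqref{eq:main} we have to locate the boundary of the local spectrum to within a negative power of $n$ without knowing what it is. We do this by showing that polynomials can be translated near an interior point at a small cost in degree, and then using H\"ormander's solution of the $\bar\partial$ equation.

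Section 2 contains the estimates for Fourier multipliers that we need. The local Fourier analysis of polynomials is developed in Section 3. It is applied to projections and interpolation in Section 4 and to Gaussian cubature in Section 5.

\section{Fourier multipliers of a convex body}

\subsection{Classical inequalities}
If $m(\xi)=\int \e^{i\xi\cdot s}d\nu(s)$ for a complex measure $\nu$ on $\RR^d$, let $\|m\|_B$ be the total variation of $\nu$. This norm is submultiplicative, and it is invariant under invertible affine changes of $\xi$. For $m\in C_c^\infty(\RR^d)$, the Cauchy--Schwarz inequality inside and outside a ball of suitable radius gives
\begin{equation}\label{eq:carlson}
 \|m\|_B\le C_d\|m\|_{L^2}^{1/2}\|m\|_{H^d}^{1/2},
\end{equation}
where $H^d$ is the $L^2$ Sobolev space of order $d$.

Suppose that $m\in C_c^\infty(\RR^d)$ vanishes for $\xi_d>b$. On each line parallel to the last axis, the density of $\nu$ is then an exponential times a function in the analytic Hardy space. We use two classical facts about that space (see \cite{Du, St}). The first is Hardy's inequality. Integrated over the lines, it reads
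\begin{equation}\label{eq:hardy}
 \int_{-\infty}^b \frac{\|m(\cdot,t)\|_B}{b-t}\,dt\le\pi\|m\|_B,
\end{equation}
where for $d=1$ the inner norm is the absolute value. For the second, fix $\psi\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$, and let $0<t_{j+1}<t_j/16$. The Littlewood--Paley square function formed with the multipliers $\psi(\cdot/t_j)$ maps the Hardy space into $L^1$ with an absolute bound. Integration over the lines and Minkowski's inequality give
\begin{equation}\label{eq:paley}
 \bigg(\sum_j\Big\|m(\xi)\,\psi\Big(\frac{b-\xi_d}{t_j}\Big)\Big\|_B^2\bigg)^{1/2}\le C\|m\|_B .
\end{equation}

\subsection{Lower bounds for multipliers}
Iterating Hardy's inequality is a familiar way to estimate Dirichlet kernels from below (cf.\ \cite{Yu, KL}). We need a version in which nothing is assumed about the multiplier in a thin layer around the boundary.

\begin{lem}\label{lem:cap}
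Let $A\subset\RR^d$ be a convex body with $0$ in its interior, $u$ a unit vector, $H=\max_{\xi\in A} u\cdot\xi$ and $0<\gamma\le1$. Suppose that $m\in C_c^\infty(\RR^d)$ vanishes outside $(1+\varepsilon)A$ and equals $1$ on the cap $\{\xi\in A: u\cdot\xi\ge(1-\gamma)H\}$. If $0<\varepsilon\le\min\{\gamma^8,2^{-2^{d+2}}\}$, then
$$
 \|m\|_B\ge b_d\big(\log \tfrac1\varepsilon\big)^d,
$$
where $b_d>0$ depends only on $d$.
\end{lem}

\begin{proof}
We use induction on $d$, and may assume that $u\cdot\xi=\xi_d$ and $H=1$. Choose $v\in A$ with $v_d=1$. For $\sqrt\varepsilon\le\sigma\le\gamma$, let $A_\sigma$ be the section of $A$ by the hyperplane $\xi_d=1-\sigma$. The point $a=(1-\sigma)v$ is in its relative interior, and $m=1$ on $A_\sigma$. If $\xi\in(1+\varepsilon)A$ lies in the same hyperplane, then
$$
 \frac{\sigma\xi+\varepsilon a}{\sigma+\varepsilon}
 =\frac{\sigma(1+\varepsilon)}{\sigma+\varepsilon}\,\frac{\xi}{1+\varepsilon}
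 +\frac{\varepsilon(1-\sigma)}{\sigma+\varepsilon}\,v
$$
is a convex combination of points of $A$, and so belongs to $A_\sigma$. Hence
$$
 \xi\in a+(1+\varepsilon/\sigma)(A_\sigma-a)\subset a+(1+\sqrt\varepsilon)(A_\sigma-a).
$$
The induction hypothesis for $A_\sigma-a$, with $\sqrt\varepsilon$ in place of $\varepsilon$ and $\gamma=1$, gives
$$
 \|m(\cdot,1-\sigma)\|_B\ge b_{d-1}\big(\tfrac12\log\tfrac1\varepsilon\big)^{d-1}.
$$
For $d=1$ this holds trivially with $b_0=1$. Since
$$
 \int_{\sqrt\varepsilon}^\gamma\frac{d\sigma}{\sigma+\varepsilon}\ge\log\frac{\gamma}{2\sqrt\varepsilon}\ge\frac14\log\frac1\varepsilon ,
$$
inequality \eqref{eq:hardy} with $b=1+\varepsilon$ proves the lemma, with $b_d=b_{d-1}/(2^{d+1}\pi)$.
\end{proof}

Thus every cap contributes $(\log\frac1\varepsilon)^d$ to the norm. The next lemma allows us to add up many such contributions by means of \eqref{eq:paley}.

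\begin{lem}\label{lem:lacunary}
Let $\Omega$ be a compact convex set that is not a polytope. For every $J$ there are a linear functional $\ell$ and exposed points $v_1,\ldots,v_J$ of $\Omega$ such that the numbers $t_j=\max_\Omega\ell-\ell(v_j)$ are positive and satisfy $t_{j+1}<t_j/16$.
\end{lem}

\begin{proof}
By Straszewicz's theorem the exposed points are dense in the set of extreme points, so it is enough to find extreme points. We use induction on the dimension of $\Omega$. There is a sequence of distinct extreme points that converges to a point $v$ of the relative boundary. Let $\ell_0$ be a linear functional that is not constant on $\Omega$ and attains its maximum over $\Omega$ at $v$. If infinitely many terms of the sequence lie outside the face $F=\{\xi\in\Omega:\ell_0(\xi)=\ell_0(v)\}$, we take $\ell=\ell_0$ and pass to a subsequence. Otherwise $F$ has lower dimension and is not a polytope. Choose $\ell_1$ and extreme points $v_j$ for $F$. These points are extreme in $\Omega$, and for $\ell=\ell_1+T\ell_0$ compactness gives
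$$
 \max_\Omega\ell-\ell(v_j)\to\max_F\ell_1-\ell_1(v_j),\qquad T\to\infty .
$$
It remains to take $T$ large.
\end{proof}

\begin{prop}\label{prop:nonpoly}
Let the convex bodies $A_n$ converge in the Hausdorff metric to a convex body $\Omega$ with $0$ in its interior, and let $0<\varepsilon_n\to0$. Suppose that $m_n\in C_c^\infty(\RR^d)$ equals $1$ on $A_n$ and vanishes outside $(1+\varepsilon_n)A_n$. If $\Omega$ is not a polytope, then $\|m_n\|_B/(\log\frac1{\varepsilon_n})^d\to\infty$.
\end{prop}

\begin{proof}
Fix $J$ and take $\ell$, $v_j$, $t_j$ from Lemma \ref{lem:lacunary}. Let $\tau_n$ be the maximum of $\ell$ on $(1+\varepsilon_n)A_n$, so that $\tau_n\to\max_\Omega\ell$, and put
$$
 m_{n,j}(\xi):=m_n(\xi)\,\psi\big((\tau_n-\ell(\xi))/t_j\big).
$$
Let the unit vector $u_j$ expose $v_j$. For some $\gamma_j>0$, the cap of $\Omega$ with parameters $u_j,\gamma_j$ lies in the open slab $t_j/2<\max_\Omega\ell-\ell(\xi)<2t_j$. Hence, for large $n$, $m_{n,j}=1$ on the cap of $A_n$ with the same parameters. By Lemma \ref{lem:cap} and \eqref{eq:paley},
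$$
 C\|m_n\|_B\ge \sqrt J\, b_d\big(\log\tfrac1{\varepsilon_n}\big)^d
$$
for large $n$, and $J$ is arbitrary.
\end{proof}

\section{Local Fourier analysis on a compact set}

\subsection{Markov sets and growth of polynomials}
Polynomials have complex coefficients unless stated otherwise, and $\|\cdot\|_K$ is the uniform norm on $K$.

\begin{defn}
A compact set $K\subset\RR^d$ is a Markov set if there are $M,r\ge1$ such that $\|\nabla p\|_K\le Ml^r\|p\|_K$ for all $l\ge1$ and $p\in\Pi_l^d$.
\end{defn}

In this section we fix a Markov set $K$ and an interior point of it. After a translation and division by the diameter, the point is the origin and
$$
 [-4a,4a]^d\subset K\subset\{x:|x|\le1\}
$$
for some $a>0$. The letters $c,C$ denote positive constants that may depend on $K$ and $a$, and $n$ is always sufficiently large. Points of $\CC^d$ are written as $z=x+iy$, and $z\cdot z=\sum z_j^2$. Define
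$$
 \Phi_l(z):=\max\left\{|p(z)|:\ p\in\Pi_l^d,\ \|p\|_K\le1\right\}.
$$
Then $\log\Phi_l$ is continuous, nonnegative and plurisubharmonic. Moreover $\Phi_l(\bar z)=\Phi_l(z)$, and $\Phi_l(z)=O(|z|^l)$ as $z\to\infty$.

\begin{lem}\label{lem:growth}
For $l\ge2$,
\begin{enumerate}
\item[(i)] $\Phi_l(z)\le \e^{Cl(1+|z|)}$ for all $z$, and $\Phi_l(x+iy)\le\e^{Cl|y|}$ if $|x|\le2a$;
\item[(ii)] $\Phi_l(iy)\ge\frac12\e^{cl|y|}$ if $|y|\le1$;
\item[(iii)] $\Phi_l(z)\le\e$ if $\operatorname{dist}(z,K)\le 1/(Ml^r)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), apply the Bernstein--Walsh inequality of $[-4a,4a]$ in each variable. The Green function of this interval is at most $C(1+|z|)$ everywhere, and at most $C|y|$ when $|x|\le2a$. For (ii), use the Chebyshev polynomial $T_{2\lfloor l/2\rfloor}(z\cdot y/|y|)$. For (iii), use Taylor's formula and Markov's inequality.
\end{proof}

The following quantities are used in the rest of the paper:
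\begin{equation}\label{eq:scales}
 \rho:=n^{-3/4},\quad \eta:=n^{-1/2},\quad\delta:=n^{-1/8},\quad k:=\lfloor\delta n/2\rfloor,\quad \omega_n:=\exp(-n^{1/9}).
\end{equation}
Let $G(z):=\exp(-z\cdot z/\rho^2)$. Treating $|x|\le2a$ and $|x|>2a$ separately, we see from (i) that
\begin{equation}\label{eq:tail}
 \Phi_n(x+iy)G(x)\le G(x)^{1/2}\qquad\text{for } |x|>\eta,\ |y|\le2\rho .
\end{equation}
The integral of $G^{1/2}$ times a fixed power of $1+|x|$ over $|x|>\eta$ is at most $\e^{-c\sqrt n}$.

\subsection{Translation of polynomials}
A translate of a polynomial bounded on $K$ can be very large near the boundary of $K$. We therefore translate along a vector field that is almost constant near the origin and very small away from it. Only about $\sqrt n$ terms of the Taylor series matter, which keeps the degree under control.

\begin{lem}\label{lem:shift}
If $n\le l\le2n$, $|x|,|x'|\le\eta$ and $|y|\le2\rho$, then
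$$
 \Phi_l(x'+iy)\le5\,\Phi_{l+k}(x+iy).
$$
\end{lem}

\begin{proof}
Let $L=\lceil C_1\log n\rceil$, $L'=\lceil n^{1/4}\rceil$ and
$$
 \varphi(z):=1-\big(1-(1-z\cdot z)^L\big)^{L'}.
$$
Then $0\le\varphi\le1$ on $K$. If $C_1$ is large enough, then
\begin{equation}\label{eq:far}
 \varphi(t)\le L'\e^{-a^2L}\le \frac1{M(2n)^r}\qquad\text{for } t\in K,\ |t|\ge a .
\end{equation}
For complex $z$ with $|z|\le2\eta$ we have $|1-(1-z\cdot z)^L|\le(1+4/n)^L-1\le n^{-1/2}$, so that
\begin{equation}\label{eq:near}
 |1-\varphi(z)|\le\exp\big(-\tfrac12n^{1/4}\log n\big).
\end{equation}

Let $p\in\Pi_l^d$ with $\|p\|_K\le1$. Put $s=x'-x$ and $p_j=(s\cdot\nabla)^jp/j!$, so that $p(z+ws)=\sum_jp_j(z)w^j$ for $w\in\CC$. If $|\operatorname{Re}z|\le a$ and $|\operatorname{Im}z|\le2\rho$, then Lemma \ref{lem:growth}(i) and Cauchy's estimate on $|w|=\e$ give $|p_j(z)|\le\e^{C\sqrt n-j}$. Hence, for $J=\lceil C_2\sqrt n\rceil$ with $C_2$ large, the polynomial $q:=\sum_{j=0}^J\varphi^jp_j$ satisfies
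\begin{equation}\label{eq:trunc}
 |q(z)-p(z+\varphi(z)s)|\le1
\end{equation}
at all such $z$ for which $|\varphi(z)|\le2$. Its degree is at most
$$
 l+2LL'J\le l+Cn^{3/4}\log n\le l+k.
$$

We claim that $\|q\|_K\le\e$. If $t$ is real and $|t|\le a$, then $t+\varphi(t)s\in K$, and $|q(t)|\le2$ by \eqref{eq:trunc}. On the rest of $K$ we use \eqref{eq:far} together with $\|p_j\|_K\le(M(2n)^r)^j/j!$.

Finally, let $z=x+iy$. By Lemma \ref{lem:growth}(i), $|p(z+ws)|\le\exp(Cn^{1/4})$ on the disk $|w-1|\le\rho$. The Schwarz lemma and \eqref{eq:near} then give $|p(z+\varphi(z)s)-p(z+s)|\le1$. Together with \eqref{eq:trunc} this yields
$$
 |p(x'+iy)|\le|q(z)|+2\le(\e+2)\,\Phi_{l+k}(z),
$$
which proves the lemma.
\end{proof}

\subsection{The local spectrum}
Let $h(y):=\log\Phi_{n+k}(iy)$, an even function of $y$. By Lemma \ref{lem:growth} there are $c_0,C_0>0$ such that
\begin{equation}\label{eq:h}
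 c_0n|y|\le h(y)\le C_0n|y|,\qquad\rho\le|y|\le2\rho .
\end{equation}
In particular $\delta h(y)\ge c_0n^{1/8}$ for these $y$. Two applications of Lemma \ref{lem:shift} give
\begin{equation}\label{eq:sandwich}
 \tfrac15\,\Phi_n(x+iy)\le\e^{h(y)}\le5\,\Phi_{n+2k}(x+iy),\qquad|x|\le\eta,\ |y|\le2\rho .
\end{equation}

\begin{defn}
The local spectrum of degree $n$ is the set
$$
 \Omega_n:=\left\{\xi\in\RR^d:\ n\,\xi\cdot y\le h(y)\ \text{ whenever } \rho\le|y|\le2\rho\right\}.
$$
For $\xi\in\RR^d$ we define $g_\xi(z):=\e^{in\xi\cdot z}G(z)$.
\end{defn}

The set $\Omega_n$ is convex and symmetric. By \eqref{eq:h} it lies between the balls of radii $c_0$ and $C_0$ about the origin. The next theorem shows that, up to the factors $1+O(\delta)$, it is exactly the set of frequencies that occur in $\Pi_n^d$ near the origin.

\begin{thm}\label{thm:spectrum}
\begin{enumerate}
\item[(i)] If $\xi\notin(1+\delta)\Omega_n$, then for all $p\in\Pi_n^d$,
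$$
 \bigg|\int_{\RR^d}p(x)g_{-\xi}(x)\,dx\bigg|\le\omega_n\e^{-|\xi|}\|p\|_K .
$$
\item[(ii)] If $\xi\in(1-3\delta)\Omega_n$, then there is an $f_\xi\in\Pi_{n-1}^d$ such that
$$
 \|f_\xi-g_\xi\|_K+\|\nabla(f_\xi-g_\xi)\|_K\le\omega_n .
$$
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $\|p\|_K\le1$ and $\rho\le|y|\le2\rho$, and move the integration to $\RR^d-iy$. There $|g_{-\xi}(x-iy)|\le\e^{4-n\xi\cdot y}G(x)$. By \eqref{eq:sandwich} and \eqref{eq:tail}, the integral is at most $C\e^{h(y)-n\xi\cdot y}$ in absolute value. If $|\xi|\le2C_0$, choose $y$ with $n\xi\cdot y>(1+\delta)h(y)$; the exponent is then at most $-c_0n^{1/8}$. If $|\xi|>2C_0$, choose $y=\rho\xi/|\xi|$; the exponent is then at most $-n^{1/4}|\xi|/2$. In both cases (i) follows.

(ii) We use H\"ormander's theorem \cite[Theorem 4.4.2]{Ho}: if $\phi$ is plurisubharmonic on $\CC^d$ and $v$ is a $\bar\partial$-closed $(0,1)$-form with $\int|v|^2\e^{-\phi}<\infty$, then $\bar\partial u=v$ has a solution with
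$$
 \int_{\CC^d}|u|^2\e^{-\phi}(1+|z|^2)^{-2}\le\int_{\CC^d}|v|^2\e^{-\phi}.
$$
Let $l=n+2k$, $\theta=1-2\delta$ and $\phi=2\theta\log\Phi_l$. Choose a smooth function $0\le\chi\le1$ that equals $1$ for $|x|\le\eta/2$, $|y|\le\rho$, is supported in $|x|\le\eta$, $|y|\le2\rho$, and satisfies $|\bar\partial\chi|\le C/\rho$. Put $v=g_\xi\,\bar\partial\chi$. On the support of $v$, either $|x|\ge\eta/2$ or $|y|\ge\rho$. For the first case we note that
\begin{equation}\label{eq:side}
 |g_\xi(z)|\le\exp\big(Cn^{1/4}-\tfrac14n^{1/2}\big),\qquad |x|\ge\eta/2,\ |y|\le2\rho .
\end{equation}
In the second case $-n\xi\cdot y\le(1-3\delta)h(y)$, so that \eqref{eq:sandwich} gives
$$
 |g_\xi(z)|\,\Phi_l(z)^{-\theta}\le5\,\e^{4-\delta h(y)}.
$$
Consequently there is a solution $u$ with
\begin{equation}\label{eq:u}
 \int_{\CC^d}|u|^2\,\Phi_l^{-2\theta}(1+|z|^2)^{-2}\le\exp(-cn^{1/8}).
\end{equation}
The function $f_\xi:=\chi g_\xi-u$ is entire. By \eqref{eq:u} and the mean value inequality it is $O(|z|^{\theta l+2})$ at infinity. It is therefore a polynomial of degree at most $\theta l+2\le(1-\delta)n+2\le n-1$.

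Let $B$ be a ball in $\CC^d$ with center in $K$ and radius $1/(M(2n)^r)\le\rho$. By Lemma \ref{lem:growth}(iii), $\Phi_l\le\e$ on $B$. At the points of $B$ where $\chi\ne1$, the estimate \eqref{eq:side} applies. Hence the holomorphic function $f_\xi-g_\xi=(\chi-1)g_\xi-u$ has norm at most $\exp(-cn^{1/8})$ in $L^2(B)$. Cauchy's estimates bound its value and its gradient at the center of $B$ by $n^C\exp(-cn^{1/8})$, which proves (ii).
\end{proof}

We shall use (i) in the following form. For $p\in\Pi_n^d$, the Fourier transform of $F(s)=p(s/n)G(s/n)$ is $\wh F(\xi)=n^d\int p\,g_{-\xi}\,dx$. Splitting $\wh F$ at the boundary of $(1+\delta)\Omega_n$, we obtain $F=F_1+F_2$ with
\begin{equation}\label{eq:split}
\begin{gathered}
 \operatorname{supp}\wh F_1\subset(1+\delta)\Omega_n,\qquad\|F_1\|_{L^2}\le\|F\|_{L^2},\\
 \|F_2\|_\infty+\|\nabla F_2\|_\infty\le Cn^d\omega_n\|p\|_K .
\end{gathered}
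\end{equation}

\subsection{The Bernstein body}
We now identify the limit of the local spectra. No rate of convergence is claimed, and none is needed.

\begin{prop}\label{prop:limit}
The sets $\Omega_n$ and $\{n^{-1}\nabla p(0): p\in\Pi_n^d\text{ real},\ \|p\|_K\le1\}$ converge in the Hausdorff metric to the same symmetric convex body.
\end{prop}

\begin{proof}
Fix a unit vector $y$, and let $H_n$ and $\beta_n$ be the values at $y$ of the support functions of the two sets. It suffices to show that $H_n$ and $\beta_n$ have a common limit.

If $p\in\Pi_n^d$ and $\|p\|_K\le1$, then the function $F$ in \eqref{eq:split} has $\|F\|_\infty\le1$ by \eqref{eq:tail}, and $\nabla F(0)=\nabla p(0)/n$. Bernstein's inequality for functions of exponential type gives $|y\cdot\nabla F_1(0)|\le(1+\delta)H_n\|F_1\|_\infty$. Thus $\beta_n\le H_n+o(1)$.

Conversely, take $\xi\in(1-3\delta)\Omega_n$ with $\xi\cdot y=(1-3\delta)H_n$, and define a real polynomial by $p(x)=\operatorname{Im}(f_\xi(x)-f_\xi(0))/(1+2\omega_n)$ for $x\in\RR^d$. Then $\|p\|_K\le1$, $p(0)=0$ and $y\cdot\nabla p(0)=n(H_n-o(1))$. For odd $j$, the polynomial $T_j\circ p\in\Pi_{jn}^d$ is bounded by $1$ on $K$ and has gradient $\pm j\nabla p(0)$ at the origin. Since $N\beta_N$ is nondecreasing, it follows that $\liminf_{N}\beta_N\ge y\cdot\nabla p(0)/n$. Letting $n\to\infty$ gives $\liminf\beta_n\ge\limsup H_n$, and the two estimates together prove the proposition.
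\end{proof}

\begin{defn}
For an interior point $x$ of a Markov set $K$, the Bernstein body $\Omega(x)$ is the limit of the sets $\{n^{-1}\nabla p(x): p\in\Pi_n^d\text{ real},\ \|p\|_K\le1\}$.
\end{defn}

For example, let $K=-K$ be a convex body. Then $\Omega(0)$ is the polar body of $K$. One inclusion is Bernstein's inequality on the chords through the origin, and the other follows by taking $T_n(u\cdot x)$ with $n$ odd and $u$ in the polar body.

\section{Projections and interpolation}

\subsection{The multiplier of a projection}
Let $P$ be a bounded projection of $C(K)$ onto $\Pi_n^d$. Its Lebesgue function $\Lambda_P(x)$, $x\in\RR^d$, is the norm of the functional $f\mapsto Pf(x)$. Thus $\|P\|=\max_K\Lambda_P$ and $1\le\Lambda_P\le\|P\|\,\Phi_n$. A projection on real functions extends to complex functions with the same Lebesgue function, so we work with complex functions. The following proposition replaces the classical average over a group. We keep the normalization of Section 3.

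\begin{prop}\label{prop:transfer}
Let $A_n=(1-4\delta)\Omega_n$. If $\|P\|\le n$, then there is an $\wt m\in C_c^\infty(\RR^d)$ that equals $1$ on $A_n$, vanishes outside $(1+7\delta)A_n$ and satisfies
$$
 \|\wt m\|_B\le C_d\max_{|x|\le\eta}\Lambda_P(x),
$$
where $C_d$ depends only on $d$.
\end{prop}

\begin{proof}
Let $Z=\int G^2dx=(\pi/2)^{d/2}\rho^d$ and define
$$
 m(\xi):=\frac1Z\int_{\RR^d}(Pg_\xi)(x)\,g_{-\xi}(x)\,dx .
$$
Write $Pf(x)=\int_Kf\,d\mu_x$, where $\mu_x$ has total variation $\Lambda_P(x)$. Then
$$
 m(\xi)=\frac1Z\int_{\RR^d}\int_K\e^{in\xi\cdot(t-x)}G(t)G(x)\,d\mu_x(t)\,dx .
$$
By \eqref{eq:tail} it follows that
\begin{equation}\label{eq:normm}
 \|m\|_B\le\frac1Z\int_{\RR^d}\Lambda_P(x)G(x)\,dx\le2^{d/2}\max_{|x|\le\eta}\Lambda_P(x)+1,
\end{equation}
and that $m$ is smooth, with derivatives of order at most $d$ bounded by $n^C$.

Outside $(1+\delta)\Omega_n$ we have $|m|\le n^C\omega_n$, by Theorem \ref{thm:spectrum}(i) applied to $Pg_\xi$. If $\xi\in(1-3\delta)\Omega_n$, then
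$$
 Pg_\xi-g_\xi=P(g_\xi-f_\xi)+(f_\xi-g_\xi)
$$
is bounded by $(n+1)\omega_n$ on $K$. Using \eqref{eq:tail} for $|x|>\eta$, we obtain $|m(\xi)-1|\le n^C\omega_n$.

It remains to remove these errors. Let $\zeta_1$ be equal to $1$ on $(1-4\delta)\Omega_n$ and supported in $(1-3\delta)\Omega_n$. Let $\zeta_2$ be equal to $1$ on $(1+\delta)\Omega_n$ and supported in $(1+2\delta)\Omega_n$. Since $\Omega_n$ contains the ball of radius $c_0$, both can be chosen smooth, with derivatives of order $j$ bounded by $C\delta^{-j}$ for $j\le d$. Let $\zeta_0$ be a dilate of a fixed function in $C_c^\infty(\RR^d)$, with $\zeta_0=1$ for $|\xi|\le2C_0$. The norm $\|\zeta_0\|_B$ depends only on $d$. The function $\wt m:=\zeta_1+(\zeta_2-\zeta_1)m$ has the required values and support, and
$$
 \wt m-\zeta_0m=\zeta_1(1-m)+(\zeta_2-\zeta_0)m .
$$
The right hand side is supported in a fixed ball and bounded by $n^C\omega_n$, and its derivatives of order at most $d$ are bounded by $n^C$. By \eqref{eq:carlson}, $\|\wt m-\zeta_0m\|_B\le1$. The assertion now follows from \eqref{eq:normm} and $\Lambda_P\ge1$.
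\end{proof}

\subsection{Lower bound for Lebesgue constants}

\begin{thm}\label{thm:faber}
There is a constant $c_d>0$, depending only on $d$, with the following property. Let $K\subset\RR^d$ be a Markov set and $x_0$ an interior point of $K$. If $n\ge n_0(K,x_0)$, then every projection $P$ of $C(K)$ onto $\Pi_n^d$ satisfies
$$
 \|P\|\ge c_d(\log n)^d .
$$
More precisely, either $\|P\|>n$, or $\Lambda_P(x)\ge c_d(\log n)^d$ at some point $x\in K$ with $|x-x_0|\le n^{-1/2}\operatorname{diam}K$.
\end{thm}

\begin{proof}
Suppose that $\|P\|\le n$. Apply Lemma \ref{lem:cap}, with $\gamma=1$ and $\varepsilon=7n^{-1/8}$, to the function $\wt m$ of Proposition \ref{prop:transfer}. For large $n$ this gives
$$
 C_d\max_{|x|\le\eta}\Lambda_P(x)\ge\|\wt m\|_B\ge b_d\,9^{-d}(\log n)^d .
$$
Undoing the normalization of $K$ completes the proof.
\end{proof}

By the uniform boundedness principle, for any sequence of projections $P_n$ onto $\Pi_n^d$ and any positive $a_n=o((\log n)^d)$ there is an $f\in C(K)$ with $\limsup\|P_nf\|_K/a_n=\infty$. In particular, no array of interpolation nodes in $K$ gives uniform convergence for all continuous functions.

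The exponent $d$ cannot be increased, even for interpolation. Let $\mathcal L_n^*$ be the interpolation operator on the simplex defined in \cite[Section 4.3]{LX}, and let $\mathcal I_n^*$ be the operator on the fundamental domain of $A_d$ defined in \cite[Section 3.7]{LX}. Both norms are shown there to be $O((\log n)^d)$, and the matching lower bound for $\mathcal I_n^*$ is stated as an expectation.

\begin{cor}
Each of $\lambda_n(\Delta^*)$, $\|\mathcal L_n^*\|$ and $\|\mathcal I_n^*\|$ is of exact order $(\log n)^d$.
\end{cor}

\begin{proof}
The region $\Delta^*$ is semialgebraic and is the closure of its interior, so it is a Markov set \cite{PP}. The change of variables in \cite[Section 5]{LX} turns $\mathcal L_n^*$ into a Lagrange interpolation operator from $C(\Delta^*)$ onto $\Pi_n^d$. By \cite[Theorem 4.7]{LX}, each fundamental function of $\mathcal L_n^*$ is the symmetrization of a fundamental function of $\mathcal I_n^*$ times a factor that is at most $(d+1)!$. Hence
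$$
 c_d(\log n)^d\le\lambda_n(\Delta^*)\le\|\mathcal L_n^*\|\le(d+1)!\,\|\mathcal I_n^*\|\le C(\log n)^d .\qedhere
$$
\end{proof}

\subsection{Domains with the optimal order}

\begin{thm}\label{thm:polytope}
Let $K\subset\RR^d$ be a Markov set with nonempty interior. If
$$
 \liminf_{n\to\infty}\frac{\lambda_n(K)}{(\log n)^d}<\infty,
$$
then $\Omega(x)$ is a polytope at every interior point $x$ of $K$.
\end{thm}

\begin{proof}
Move $x$ to the origin. Along a subsequence there are projections of norm $O((\log n)^d)$. Proposition \ref{prop:transfer} provides multipliers of norm $O((\log n)^d)$ that equal $1$ on $A_n$ and vanish outside $(1+7n^{-1/8})A_n$. By Proposition \ref{prop:limit}, $A_n\to\Omega(0)$. By Proposition \ref{prop:nonpoly}, $\Omega(0)$ is a polytope.
\end{proof}

Since the polar of a polytope is a polytope, the example at the end of Section 3 gives the following.

\begin{cor}
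If a centrally symmetric convex body $K$ is not a polytope, then $\lambda_n(K)/(\log n)^d\to\infty$.
\end{cor}

\section{Gaussian cubature and lattice tiling}

Let $\mu$ be a finite positive measure on $K$. A cubature formula
\begin{equation}\label{eq:cuba}
 \int_Kf\,d\mu=\sum_{j=1}^Nw_jf(x_j),\qquad f\in\Pi_{2n+1}^d,
\end{equation}
with nodes $x_j\in\RR^d$ is called Gaussian if $N=\dim\Pi_n^d$. We assume that $\mu$ satisfies a Nikolskii inequality
\begin{equation}\label{eq:nik}
 \|p\|_K\le Cn^C\|p\|_{L^2(\mu)},\qquad p\in\Pi_n^d,\quad n\ge1 .
\end{equation}
This is the same as saying that the uniform norms of the orthonormal polynomials grow at most like a power of the degree. It holds for the Chebyshev weight of the second kind on $\Delta^*$, and for any weight bounded away from zero on a Lipschitz domain.

\begin{thm}\label{thm:gauss}
Let $K\subset\RR^d$ be a Markov set, and let $\mu$ satisfy \eqref{eq:nik} and have Gaussian cubature formulas for infinitely many $n$. If $\mu$ has a positive continuous density near an interior point $x$ of $K$, then $\Omega(x)$ is a polytope that tiles $\RR^d$ by translations along a lattice.
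\end{thm}

\begin{proof}
Lev and Matolcsi \cite{LM} proved that if $\Omega$ is a convex body and $L^2(\Omega)$ has an orthogonal basis of exponentials, then $\Omega$ is a polytope that tiles $\RR^d$ with a lattice. We construct such a basis from the nodes.

Normalize $K$ as in Section 3 with $x=0$, and multiply $\mu$ by a constant so that its density at $0$ is $1$. Let $\Omega=\Omega(0)$. Let $PW$ be the space of functions in $L^2(\RR^d)$ with spectrum in $\Omega$, whose reproducing kernel is
$$
 S_s(t)=(2\pi)^{-d}\int_\Omega\e^{i\xi\cdot(t-s)}d\xi .
$$
For $p\in\Pi_n^d$ write $p^\sharp(s)=n^{-d/2}p(s/n)$. Section 3 gives the following two facts.

\begin{enumerate}
\item[(a)] If $p_n\in\Pi_n^d$ and $\|p_n\|_{L^2(\mu)}\le1$, then a subsequence of $p_n^\sharp$ converges locally uniformly to an $F\in PW$ with $\|F\|_{L^2}\le1$.
\item[(b)] If $\wh F$ is smooth with compact support in the interior of $\Omega$, then there are $p_n\in\Pi_{n-1}^d$ such that $p_n^\sharp\to F$ locally uniformly, $\|p_n\|_{L^2(\mu)}\to\|F\|_{L^2}$ and $\int|nx|^2|p_n|^2d\mu=O(1)$.
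\end{enumerate}
For (a), the function $p_n^\sharp(s)G(s/n)$ has norm at most $1+o(1)$ in $L^2(\RR^d)$, by \eqref{eq:tail} and \eqref{eq:nik}. By \eqref{eq:split} it differs uniformly by $o(1)$ from a function of no larger norm with spectrum in $(1+\delta)\Omega_n$. It remains to take a weak limit and use Proposition \ref{prop:limit}. For (b), note that $F(nx)G(x)=(2\pi)^{-d}\int\wh F(\xi)g_\xi(x)\,d\xi$. By Theorem \ref{thm:spectrum}(ii) and Proposition \ref{prop:limit}, there is therefore a $p_n\in\Pi_{n-1}^d$ within $Cn^{d/2}\omega_n$ of $n^{d/2}F(nx)G(x)$ on $K$. It has the stated properties.

Let $K_n(\cdot,\cdot)$ be the reproducing kernel of $\Pi_n^d$ in $L^2(\mu)$. Let $s_n\to s$ and $q_n=n^{-d/2}K_n(\cdot,s_n/n)$. Then $\langle p,q_n\rangle=p^\sharp(s_n)$ for $p\in\Pi_n^d$, so (a) and (b) show that $\|q_n\|_{L^2(\mu)}\to\|S_s\|_{L^2}$. By (a), every subsequence of $q_n^\sharp$ has a limit point $F\in PW$ with $\|F\|_{L^2}\le\|S_s\|_{L^2}$ and $F(s)=\|S_s\|_{L^2}^2$. This forces $F=S_s$. Hence
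\begin{equation}\label{eq:kernel}
 n^{-d}K_n(t/n,s/n)\to S_s(t)\qquad\text{locally uniformly in } s,t .
\end{equation}

Now let $n$ run through the degrees for which \eqref{eq:cuba} is Gaussian. The matrix $E$ of the values of an orthonormal basis of $\Pi_n^d$ at the nodes is square, and $E^*\operatorname{diag}(w_j)E=I$. It follows that $K_n(x_i,x_j)=\delta_{i,j}/w_j$, and in particular $w_j>0$. By \eqref{eq:kernel}, the points $nx_j$ in any fixed ball are uniformly separated for large $n$. Along a subsequence, the sets $\{nx_j\}$ therefore converge to a discrete set $\Sigma$. Again by \eqref{eq:kernel}, the functions $S_s$, $s\in\Sigma$, are mutually orthogonal, and $n^dw_j\to1/S_s(s)$ when $nx_j\to s$.

To prove completeness, take $F$ and $p_n$ as in (b). Applying \eqref{eq:cuba} to $|p_n|^2$ and to $|nx|^2|p_n|^2$ gives
$$
 \|p_n\|_{L^2(\mu)}^2=\sum_{|nx_j|\le R}n^dw_j\,|p_n^\sharp(nx_j)|^2+O(R^{-2}),
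$$
uniformly in $n$. Let $n\to\infty$ with $R$ fixed and different from $|s|$ for all $s\in\Sigma$, and then let $R\to\infty$. We obtain
$$
 \|F\|_{L^2}^2=\sum_{s\in\Sigma}\frac{|F(s)|^2}{S_s(s)} .
$$
Such functions $F$ are dense in $PW$, so $\{S_s:s\in\Sigma\}$ is an orthogonal basis of $PW$. Equivalently, $\{\e^{-is\cdot\xi}:s\in\Sigma\}$ is an orthogonal basis of $L^2(\Omega)$.
\end{proof}

\end{document}
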